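\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theoi}{Theorem}
\newtheorem{coroi}[theoi]{Corollary}
\newtheorem{ques}{Question}
\newenvironment{prv}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\bP}{\mathbf P}
\newcommand{\bD}{\mathbf D}
\newcommand{\Fl}{\mathfrak F}
\newcommand{\fu}{\mathfrak u}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title[Rational points and hypersurfaces with simple singularities]{On the rational points of the projective varieties attached to complete families of hypersurfaces with simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge 1000$ be even and let $d\ge 7$. A general linear system of dimension at most $6$ of hypersurfaces of degree $d$ in $\mathbb P^{n+1}$ has a smooth ramified cover $Y$ over which the variation of Hodge structure of the family extends. We prove the Bombieri--Lang conjecture, in its strong form, for these projective varieties. When $Y$ is a surface, it has finitely many points over every number field. We obtain this from a non-density theorem for the larger set of adelic points that come from a Galois section.
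\end{abstract}

\maketitle

An idea of Carlson and Toledo, developed in \cite{Sim,Meg,EM}, produces smooth \emph{projective} varieties of general type carrying an integral variation of Hodge structure whose period domain is not hermitian. These varieties have been studied for their cohomology and their universal cover. We consider here their arithmetic. The Bombieri--Lang conjecture predicts that the rational points of a variety of general type over a number field are not Zariski dense. Its strong form predicts that only finitely many of them lie outside a proper closed subset which does not depend on the number field.

Let us recall the construction. Fix an even integer $n\ge 2$ and an integer $d\ge 7$. Let $\bP$ be the projective space of hypersurfaces of degree $d$ in $\mathbb P^{n+1}$, let $\Delta\subset\bP$ be the discriminant, and put $\bP^\circ=\bP-\Delta$. We write $X_x$ for the hypersurface corresponding to $x$. The groups $H^n_{\rm prim}(X_x,\Z)(n/2)$ form a polarized variation of Hodge structure $\V$ of weight $0$ on $\bP^\circ$. We denote its rank by $N$. Its monodromy group $\Gamma$ is Zariski dense in the orthogonal group $O_N$ \cite{Bea}.

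Fix $m\ge 3$, and let $\Gamma(m)\subset\Gamma$ be the kernel of reduction modulo $m$. For a general linear subspace $\Pi\subset\bP$, let
\[\pi:Y_\Pi\to\Pi\]
be the normalization of $\Pi$ in the cover of $\Pi-\Delta$ defined by $\Gamma(m)$. If $1\le\dim\Pi\le 6$, all members of $\Pi$ have simple singularities. As $n$ is even, the local monodromy groups are finite, and it follows that $Y_\Pi$ is smooth and that $\V$ extends to $Y_\Pi$. Here ``general'' refers to a dense Zariski open subset of the Grassmannian. We may thus take $\Pi$ defined over a number field, and then so is $Y_\Pi$. All number fields are viewed inside $\C$.

Our main result needs two definitions. A \emph{complete family} over a number field $K$ is a smooth projective geometrically connected $K$-variety $Y$ with a morphism $f:Y\to\bP_K$, generically finite onto its image, such that $Y^\circ=f^{-1}(\bP^\circ)$ is not empty and $f^*\V$ extends to a local system on $Y(\C)$. It has \emph{large monodromy} if the Zariski closure of its monodromy group contains $SO_N$.

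A \emph{Selmer point} of $Y$ is a family of points $x_v\in Y(K_v)$, indexed by the finite places of $K$, with the following property: there is a continuous section of $\pi_1^{\text{\'et}}(Y)\to G_K$ whose restriction to each $G_{K_v}$ is conjugate to the section defined by $x_v$. Rational points give Selmer points. So do all adelic points which survive the finite descent obstruction \cite{HS}.

\begin{theoi}\label{main}
Let $n\ge 1000$ be even and let $d\ge 7$. Let $Y$ be a complete family with large monodromy over a number field $K$. There is a set of primes $p$ of positive density, totally split in $K$, with the following property. There are proper Zariski closed subsets $Z_v\subset Y_{K_v}$, for $v\mid p$, such that every Selmer point satisfies $x_v\in Z_v$ for at least one $v\mid p$.

In particular, $Y(K)$ is not Zariski dense in $Y$.
\end{theoi}

\begin{coroi}\label{lang}
Let $n$ and $d$ be as in Theorem \ref{main}. Let $\Pi\subset\bP$ be a general linear subspace defined over $\overline\Q$, with $1\le\dim\Pi\le 6$. Then $Y_\Pi$ is smooth and projective, and its canonical class is ample. There is a proper closed subset $E_\Pi\subset Y_\Pi$ such that $Y_\Pi(K)-E_\Pi$ is finite for every number field $K$ over which $Y_\Pi$ is defined. If $\dim\Pi=2$, then $Y_\Pi(K)$ is finite.
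\end{coroi}

\begin{coroi}\label{modm}
Let $n$ and $d$ be as in Theorem \ref{main}. Let $\Pi\subset\bP$ be a general plane defined over a number field $K$, and let $m\ge3$. A given $G_K$-module is isomorphic to $H^n(X_{x,\overline K},\Z/m)$ for only finitely many $x\in(\Pi-\Delta)(K)$.
\end{coroi}

The bound on $n$ serves only in the numerical Lemma \ref{num}, and it is certainly not optimal. We do not treat small values of $n$. In particular, families of surfaces in $\mathbb P^3$ are out of reach of our estimate.

The classical cases of the Bombieri--Lang conjecture rest on the theorems of Faltings on abelian schemes \cite{Fa1} and on subvarieties of abelian varieties \cite{Fa2}. We know no way to apply them to $Y_\Pi$ in dimension at least two; see \ref{open}. The recent preprint \cite{SU} refers to an announcement of Alp\"oge concerning the non-density of rational points on varieties of general type. We have not seen that work and do not use it. That non-density statement would give another route to the two corollaries. It says nothing about the Selmer points of Theorem \ref{main}.

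We follow the method of Lawrence and Venkatesh \cite{LV}. They prove non-density of $\Z[1/S]$-points on the base of a \emph{smooth} projective family, with large monodromy and sufficiently spread out Hodge numbers. Their theorem concerns integral points of the affine variety $Y^\circ$. A rational point of $Y$ need not be integral at any prescribed prime, so the $p$-adic period map has to be controlled near the singular members of the family. We do this with theorems of Liu--Zhu \cite{LZ}, Shimizu \cite{Shi} and Ochiai \cite{Och}. The use of Shimizu's theorem in this method, and the passage to Selmer points, are due to Betts and Stix \cite{BS} in the case of curves. The bound on the centralizer of Frobenius and the dimension count of Section \ref{sec3} adapt \cite[\S\S10--11]{LV}. Arbitrary number fields are handled by restriction of scalars, as in \cite{LS}. Finally, we pass to the strong form of the conjecture as Baldi, Klingler and Ullmo do for integral points in \cite{BKU2}.

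\section{The covers $Y_\Pi$ and the extension of the $\ell$-adic local systems}

\subsection{Smoothness and positivity}

The first assertion below is due to \cite{Sim,Meg}; see also \cite[\S1.1]{EM}. We recall the argument.

\begin{prop}\label{geom}
Let $\Pi\subset\bP$ be general of dimension $k$, with $1\le k\le 6$.
\begin{enumerate}
\item $Y_\Pi$ is smooth and connected, and $\V$ extends to $Y_\Pi$ with monodromy group $\Gamma(m)$.
\item The canonical class of $Y_\Pi$ is ample.
\item The period map is non-constant on every irreducible curve of $Y_\Pi$, and every such curve has geometric genus at least $2$.
\end{enumerate}
\end{prop}

\begin{prv}
(1) Since $d\ge7$, the bundle $\mathcal O(d)$ is $7$-jet ample. Hence, outside a subset of codimension at least $7$ in $\bP$, the singularities of $X_x$ are simple and $\bP$ induces a versal deformation of all of them simultaneously \cite{Meg,EM}. A general $\Pi$ avoids this subset and is transverse to the equisingular strata.

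Locally, $\Pi$ is therefore the product of a smooth germ and of $\prod_i\mathfrak h_i/W_i$, where $W_i$ is the Weyl group of the $i$-th singular point and $\mathfrak h_i$ is its reflection representation. The local monodromy group is $\prod_i W_i$. The group $\Gamma(m)$ is torsion free, so $Y_\Pi$ is locally the product of the same smooth germ and of $\prod_i\mathfrak h_i$, and the local monodromy on $Y_\Pi$ is trivial. Finally, $\pi_1(\Pi-\Delta)\to\pi_1(\bP^\circ)$ is onto by Zariski's theorem.

(2) The map $\pi$ is finite and is ramified to order $2$ along $\Delta$. So $2K_{Y_\Pi}$ is the pullback of $\mathcal O(\deg\Delta-2k-2)$, and $\deg\Delta=(n+2)(d-1)^{n+1}>14$.

(3) The Hodge filtration extends along with the local system \cite{Gr2}. The line bundle $\lambda=\bigotimes_a\det F^a$ has non-negative degree on every curve, and degree zero exactly when the period map is constant on that curve \cite{Gr2}. Its class is invariant under the Galois group of $\pi$, hence is a multiple of $\pi^*c_1(\mathcal O(1))$ in $H^2(Y_\Pi,\Q)$. This multiple is positive, since the monodromy is infinite and so the period map is not constant. This gives the first claim. The second follows, because a horizontal holomorphic map from $\C$ to a period domain is constant \cite{GS}.
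\end{prv}

\subsection{Arithmetic properties of the extension}

From now until the end of Section \ref{sec4}, $Y$ is a complete family over $K$. We put $h_a=\dim\gr_F^a\V$, so that $h_{-a}=h_a$. For a prime $\ell$, let $\V_\ell$ be the lisse $\Q_\ell$-sheaf on $Y^\circ$ with fibres $H^n_{\rm prim}(X_{f(y)},\Q_\ell)(n/2)$. It carries a non-degenerate symmetric form with values in $\Q_\ell$.

Choose a finite set of places $S$ such that $Y$ has a smooth projective model $\mathcal Y$ over $\mathcal O_{K,S}$ with geometrically connected fibres, and such that $f$ extends to $\mathcal Y$. Enlarge $S$ so that the open set $\mathcal Y^\circ$ over which the hypersurface is smooth meets every fibre.

\begin{prop}\label{ext}
For every prime $\ell$:
\begin{enumerate}
\item $\V_\ell$ extends to a lisse sheaf on $\mathcal Y[1/\ell]$, pure of weight $0$.
\item For $v\mid\ell$, its restriction to $Y_{K_v}$ is a de Rham local system. At every point of $Y(K_v)$, the Hodge--Tate weight $a$ has multiplicity $h_a$.
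\end{enumerate}
\end{prop}

\begin{prv}
(1) By hypothesis, $\V_\ell$ is unramified along the divisors contained in $Y-Y^\circ$. These account for all the points of codimension one of $\mathcal Y-\mathcal Y^\circ$. As $\mathcal Y$ is regular, the sheaf extends by Zariski--Nagata purity. On each closed fibre it is pure of weight $0$ on a dense open set, hence everywhere \cite[1.8.10]{Del}.

(2) By \cite{LZ}, a local system on a smooth geometrically connected variety over $K_v$ which is de Rham at one closed point is de Rham. The associated vector bundle with connection is filtered by subbundles, and its formation commutes with pullback. It thus suffices to consider one closed point of $Y^\circ$, where the claim is the de Rham comparison theorem.
\end{prv}

\subsection{A question on the fundamental group}\label{open}

The variation $\V$ does not come from a family of abelian varieties. The kernel of $\pi_1(Y_\Pi)\to\Gamma(m)$ could however give rise to other variations, and we do not settle the following.

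\begin{ques}
Suppose $\dim\Pi\ge2$. Does some finite \'etale cover of $Y_\Pi$ have a non-constant morphism to an abelian variety, or to a moduli space of abelian varieties?
\end{ques}

\section{The Galois representations attached to Selmer points}

For each Selmer point $x$, we fix a section as in the definition. Composing it with the monodromy of $\V_\ell$ gives an orthogonal representation $V_{x,\ell}$ of $G_K$. Its restriction to $G_{K_v}$ is isometric to $x_v^*\V_\ell$. We show that these representations have finitely many semisimplifications (\ref{ss21}), derive a constraint on their Hodge--Tate weights (\ref{ss22}), and then choose the prime $p$ (\ref{ss23}).

\subsection{Finiteness of the semisimplifications}\label{ss21}

\begin{lem}\label{fin}
Fix $\ell$. The representations $V_{x,\ell}$ are unramified and pure of weight $0$ outside $S$ and $\ell$. Their semisimplifications fall into finitely many isomorphism classes.
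\end{lem}

\begin{prv}
Let $v\notin S$ with $v\nmid\ell$. As $\mathcal Y$ is proper, $x_v$ extends to an $\mathcal O_v$-point. By Proposition \ref{ext}, $V_{x,\ell}$ is unramified and pure at $v$. The trace of Frobenius depends only on the reduction of $x_v$, so it takes finitely many values as $x$ varies.

By Faltings' lemma \cite[proof of Satz 5]{Fa1}, there is a finite set of such places $v$ whose Frobenius traces determine any semisimple $N$-dimensional $\Q_\ell$-representation unramified outside $S$ and $\ell$. The lemma follows.
\end{prv}

\subsection{The weights at the places above $p$}\label{ss22}

For a filtered vector space $M$, put $t(M)=\sum_j j\dim\gr^j_FM$.

\begin{lem}\label{bal}
Let $p$ be totally split in $K$, and let $M$ be a $G_K$-subrepresentation of $\mathfrak{so}(V_{x,p})$. There is a place $v\mid p$ such that $t(D_{\rm dR}(M|_{G_{K_v}}))\ge0$.
\end{lem}

\begin{prv}
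Let $\chi$ be the determinant of the representation of $G_\Q$ induced from $M$. The restriction of this induced representation to $G_{\Q_p}$ is $\bigoplus_{v\mid p}M|_{G_{K_v}}$. So $\chi$ is Hodge--Tate, and its weight is, up to sign, $\sum_{v\mid p}t(D_{\rm dR}(M|_{G_{K_v}}))$. By class field theory, $\chi$ is the product of a character of finite order and the corresponding power of the cyclotomic character. But $\chi$ is pure of weight $0$, so the sum vanishes.
\end{prv}

\subsection{The choice of $p$}\label{ss23}

Let $g_j=\dim\gr_F^j\Lambda^2\V$ be the Hodge numbers of the adjoint representation. For $\gamma\in O_N$, let $z(\gamma)$ be the algebraic multiplicity of the eigenvalue $1$ of $\Lambda^2\gamma$. It depends only on the characteristic polynomial of $\gamma$. If $\gamma$ is semisimple, it is the dimension of the centralizer of $\gamma$.

\begin{lem}\label{choice}
Fix $\ell$. There is a set of primes $p\ne\ell$ of positive density, totally split in $K$ and prime to $S$, such that
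\[z(\Fr_v\mid V_{x,\ell})\le g_0\]
for all $v\mid p$ and all Selmer points $x$.
\end{lem}

\begin{prv}
By Lemma \ref{fin}, it is enough to treat finitely many of the representations $V_{x,\ell}$. Choose a finite Galois extension $K'$ of $\Q$, containing $K$, such that in each of them the image of $G_{K'}$ has connected Zariski closure. Let $G$ be one of these images and $H$ its Zariski closure.

The Hodge--Tate cocharacter at a place above $\ell$ takes its values in $H_{\C_\ell}$ \cite{Sen}. Its weights have multiplicities $h_a$ by Proposition \ref{ext}, so its general value satisfies $z=g_0$. Therefore $\{z>g_0\}$ is a proper Zariski closed subset of $H$, stable under conjugation. Every non-empty open subset of the compact $\ell$-adic Lie group $G$ is Zariski dense in $H$. So $\{z>g_0\}$ meets $G$ in an analytic subset with empty interior, which has Haar measure zero.

By Chebotarev's theorem \cite[I.2.2]{Ser}, the places of $K'$ whose Frobenius lies in this subset have density zero. Among the primes totally split in $K'$, those lying below such a place thus form a set of density zero. We discard them for each of the finitely many groups $G$, along with $\ell$ and the primes below $S$.
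\end{prv}

\section{Filtrations with prescribed graded pieces}\label{sec3}

The representations $V_{x,p}$ are not known to be semisimple. We bound the freedom that this leaves to the Hodge filtration (\ref{ss31}), and evaluate the bound for hypersurfaces (\ref{ss32}). Put
\[\sigma_1=\sum_{j>0}j\,g_j,\qquad \sigma_2=\sum_{j>0}j^2g_j.\]

\subsection{A lemma on isotropic flags}\label{ss31}

Let $D$ be a non-degenerate quadratic space of dimension $N$ over an algebraically closed field of characteristic zero, and let $\Phi\in O(D)$ be semisimple. Let $\Fl$ be the variety of filtrations $F$ of $D$ with $(F^a)^\perp=F^{1-a}$ and $\dim\gr_F^a=h_a$. Since $h_0>0$, it is homogeneous under $SO(D)$. Its dimension is $\sum_{j>0}g_j$.

A \emph{pair} $(W,F)$ consists of a point $F\in\Fl$ and a flag $0=W_0\subset\dots\subset W_r$ of totally isotropic $\Phi$-stable subspaces, where $r\ge0$. We put
\[\gr_iW=W_i/W_{i-1}\quad(1\le i\le r),\qquad \gr_0W=W_r^\perp/W_r.\]
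Two pairs $(W,F)$ and $(W',F')$ have the \emph{same type} if $r=r'$ and there are isomorphisms of filtered spaces $\alpha_i:\gr_iW\to\gr_iW'$, for $0\le i\le r$, which commute with $\Phi$. Let $\fu_W\subset\mathfrak{so}(D)$ be the Lie algebra of the unipotent radical of the stabilizer of $W$. We give it the filtration induced by $F$.

\begin{lem}\label{flag}
Let $(W,F)$ be a pair with $t(\fu_W)\ge0$. The filtrations $F'$ occurring in pairs of the same type lie in a closed subset of $\Fl$ of codimension at least
\[\frac{\sigma_1^2}{4\sigma_2}-z(\Phi).\]
\end{lem}

\begin{prv}
Let $Q\subset SO(D)$ be the stabilizer of $W$, and $U$ its unipotent radical. Two parabolic subgroups always share a maximal torus. Hence every element of $\Fl$ is defined by a cocharacter of $Q$. In particular, it induces a self-dual filtration on $\gr_0W$, and dual filtrations on $\gr_iW$ and $W_{i-1}^\perp/W_i^\perp$. The same holds for $W'$.

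\smallskip\noindent\emph{First step: moving $W'$ to $W$.}
The adjoint $\alpha_0^*$ is a filtered isomorphism commuting with $\Phi$. The automorphism $\alpha_0^*\alpha_0$ has a square root $\beta$ which is a polynomial in $\alpha_0^*\alpha_0$. Replacing $\alpha_0$ by $\alpha_0\beta^{-1}$, we may assume that $\alpha_0$ is an isometry.

As $\Phi$ is semisimple, there is a $\Phi$-stable decomposition $D=\bigoplus_{i=-r}^rD_i$ with $W_i=D_1\oplus\dots\oplus D_i$ and with $D_i\perp D_j$ for $i+j\ne0$. Choose one for $W'$ as well. The maps $\alpha_i$ on $D_i$ for $i\ge 0$, and their inverse transposes on $D_{-i}$, define an element $\gamma\in O(D)$. It commutes with $\Phi$ and carries $W$ to $W'$. The filtrations $F$ and $F''=\gamma^{-1}F'$ induce the same filtration on each $\gr_iW$.

\smallskip\noindent\emph{Second step: $F''\in U\cdot F$.}
The stabilizer $L$ of the decomposition $\bigoplus D_i$ is a Levi subgroup of $Q$, and every cocharacter of $Q$ is $U$-conjugate to a cocharacter of $L$. So each of $F$ and $F''$ is $U$-conjugate to a filtration which is the direct sum of its traces on the $D_i$. Such a filtration is determined by the filtrations it induces on the $\gr_iW$, and $U$ does not change these. This proves the claim. Thus $F'$ lies in $Z(\Phi)\cdot U\cdot F$, where $Z(\Phi)$ is the centralizer of $\Phi$. This set has dimension at most $z(\Phi)+\dim\fu_W/F^0\fu_W$.

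\smallskip\noindent\emph{Third step: counting roots.}
Choose a maximal torus of $Q$ containing a cocharacter $\mu$ which defines $F$. Let $R$ be the set of roots $\rho$ of $SO(D)$ with $\langle\mu,\rho\rangle>0$, so that $|R|=\dim\Fl$. Let $B$ be the set of $\rho\in R$ such that $-\rho$ occurs in $\fu_W$, and put $A=R-B$. Then $|B|=\dim\fu_W/F^0\fu_W$, so the codimension we seek is at least $|A|-z(\Phi)$.

Every element of $R$ which occurs in $\fu_W$ belongs to $A$. Hence
\[\sum_{\rho\in A}\langle\mu,\rho\rangle-\sum_{\rho\in B}\langle\mu,\rho\rangle\ \ge\ t(\fu_W)\ \ge\ 0.\]
The two sums add up to $\sigma_1$, so the first is at least $\sigma_1/2$. The Cauchy--Schwarz inequality gives $\sigma_1^2/4\le|A|\,\sigma_2$.
\end{prv}

\subsection{An estimate for the Hodge numbers of hypersurfaces}\label{ss32}

\begin{lem}\label{num}
If $n\ge1000$ and $d\ge7$, then $\dfrac{\sigma_1^2}{4\sigma_2}-g_0\ge\dim\bP$.
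\end{lem}

\begin{prv}
Let $r_j$ be the coefficient of $T^j$ in $(1+T+\dots+T^{d-2})^{n+2}$, and put $c=(n+2)(d-2)/2$. By \cite{Gr1}, $h_a=r_{c+ad}$. Put $e_j=\sum_ah_ah_{j-a}$. Log-concave sequences without internal zeros are stable under convolution. So $(r_{c+j})$, $(h_j)$ and $(e_j)$ are log-concave, even in $j$, and non-increasing for $j\ge0$. In particular,
\begin{equation}\label{eq1}
(d-1)^{n+2}=\sum_jr_j\le2d\sum_{a\ge0}h_a=d(N+h_0).
\end{equation}
By \cite{MR}, a sum of $k\ge3$ independent random variables, each uniform on $q\ge2$ consecutive integers, takes any given value with probability less than $\sqrt{6/(\pi k(q^2-1))}$. With $k=n+2$ and $q=d-1$, this gives
\[\frac{N+h_0}{h_0}\ge\sqrt{\frac{\pi(n+2)(d-2)}{6d}}\ge\sqrt{\frac{1002\cdot5\,\pi}{42}}>19.\]
Therefore $e_0\le Nh_0\le N^2/18$.

We have $2g_j=e_j-h_{j/2}$, where $h_{j/2}=0$ for odd $j$. Put $\tau_k=\sum_{j>0}j^ke_j$. Then
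\[g_0\le\frac{N^2}{36},\qquad \tau_0=\frac{N^2-e_0}2\ge\frac{17N^2}{36},\qquad \sigma_2\le\frac{\tau_2}2.\]
Since $\sum_b b\,h_b=0$, convexity gives $\tau_1=\sum_{a,b}h_ah_b\max(a+b,0)\ge N\sum_{a>0}a\,h_a$. Hence
\[2\sigma_1=\tau_1-2\sum_{a>0}a\,h_a\ge(1-2/N)\,\tau_1.\]

The tails $u_i=\sum_{j>i}e_j$ form a log-concave sequence, so $u_0u_{i+i'}\le u_iu_{i'}$ for $i,i'\ge0$. Summing over $i$ and $i'$ gives
\[\tau_0\sum_{j>0}\frac{j(j+1)}2e_j\le\tau_1^2,\]
and so $\tau_0\tau_2\le2\tau_1^2$. Combining these inequalities, we obtain
\[\frac{\sigma_1^2}{4\sigma_2}-g_0\ \ge\ \Bigl(1-\frac2N\Bigr)^2\frac{\tau_0}{16}-\frac{N^2}{36}\ \ge\ \frac{17(N-2)^2-16N^2}{576}.\]
The right-hand side is at least $N^2/600$ as soon as $N\ge1700$.

Finally, \eqref{eq1} gives $N\ge(d-1)^{n+2}/(2d)$. Since $(d-1)^2\ge4(d+1)$, we get $N^2\ge4^{n-1}(d+1)^{n+1}$. As $\dim\bP<(d+1)^{n+1}$, the lemma follows.
\end{prv}

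\section{The $p$-adic period map across the discriminant}\label{sec4}

Let $v$ be a place with $K_v=\Q_p$. We describe how the local Galois representation varies on all of $Y(K_v)$, including near the points where the hypersurface is singular. Together with the estimates of Section \ref{sec3}, this will prove Theorem \ref{main}.

\subsection{The theorems of Shimizu and Ochiai}

For a de Rham representation $M$ of $G_{\Q_p}$, put
\[\bD(M)=D_{\rm dR}(M)\otimes_{\Q_p}\overline\Q_p=D_{\rm pst}(M)\otimes_{\Q_p^{\rm nr}}\overline\Q_p.\]
This space carries the Hodge filtration and Fontaine's linear action of the Weil group. Fix a geometric Frobenius element $\Fr$ of the Weil group, and let $\Phi$ be the semisimple part of its action. Then $\bD$ is an exact tensor functor to filtered spaces with a semisimple automorphism, and it sends morphisms to strict morphisms.

Let $(\mathcal E,\nabla,F)$ be the filtered bundle with connection attached to the de Rham local system $\V_p$ on $Y_{K_v}$. It has a horizontal quadratic form, and its fibre at $y$ is $D_{\rm dR}(y^*\V_p)$ \cite{LZ}. Over $Y^\circ$, it is the twisted primitive de Rham cohomology of the family, with its Gauss--Manin connection \cite{Sch}.

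\begin{prop}\label{disc}
Every point of $Y(K_v)$ has a neighbourhood $\Omega$, isomorphic to a closed polydisc, with the following properties. The connection $\nabla$ is trivial on $\Omega$. For $y,y'\in\Omega(K_v)$, parallel transport is an isometry $\bD(y^*\V_p)\to\bD(y'^*\V_p)$ which commutes with $\Phi$.
\end{prop}

\begin{prv}
By \cite[Theorems 1.9 and 9.2]{Shi}, the point has an affinoid neighbourhood on which $\nabla$ is trivial, and on which $\V_p$ becomes horizontal semistable over a finite Galois extension $L/\Q_p$. This provides a $(\varphi,\mathrm{Gal}(L/\Q_p))$-module $D_0$ over the maximal unramified subfield $L_0$ of $L$, such that $D_0\otimes_{L_0}L$ is the space of horizontal sections of $\mathcal E_L$.

By functoriality of the period rings, a $\Q_p$-point $y$ of the neighbourhood induces a morphism of $(\varphi,\mathrm{Gal}(L/\Q_p))$-modules $D_0\to D_{{\rm st},L}(y^*\V_p)$. After tensoring with $L$, it is the evaluation of horizontal sections at $y$, so it is an isomorphism; compare \cite[\S3]{BS}. Parallel transport therefore commutes with the Weil group. It remains to shrink the neighbourhood to a polydisc.
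\end{prv}

For such an $\Omega$, let $D$ be the space of horizontal sections of $\mathcal E$, tensored with $\overline\Q_p$. It has a quadratic form and a well-defined semisimple isometry $\Phi$, as in \ref{ss31}. The variety $\Fl$ is defined over $\Q_p$, and the Hodge filtration gives a rigid analytic \emph{period map} $\mathcal P:\Omega\to\Fl$.

\begin{prop}\label{ochiai}
Let $\ell\neq p$ and $y\in Y^\circ(K_v)$. The characteristic polynomials of $\Phi$ on $\bD(y^*\V_p)$ and of $\Fr$ on $y^*\V_\ell$ have rational coefficients and are equal.
\end{prop}

\begin{prv}
Let $X$ be any smooth proper variety over $\Q_p$, with no hypothesis on its reduction, and let $k\ge0$. By \cite[Theorems B and D]{Och}, the alternating sums of the traces of $\Fr^k$ on the spaces $H^i(X_{\overline\Q_p},\Q_\ell)$ and on the spaces $\bD(H^i(X_{\overline\Q_p},\Q_p))$ are the same rational integer. For $X=X_{f(y)}$, the powers of the hyperplane class span a complement to $H^n_{\rm prim}$, and they contribute equally to the two sums. So all powers of $\Fr$ have the same traces on the two primitive parts.
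\end{prv}

\subsection{The theorem of Bakker--Tsimerman}

Suppose that $Y$ has large monodromy. Then $\Fl_\C$ is the compact dual attached to the connected monodromy group. We use the following case of \cite[Theorem 1.1]{BT}. Let $\mathcal Z\subset\Fl_\C$ be closed of codimension at least $\dim Y$. Then no positive-dimensional irreducible component of the preimage of $\mathcal Z$ under a local complex period map is Zariski dense in $Y^\circ_\C$. The transfer to $\Omega$ follows \cite[\S9]{LV}.

\begin{lem}\label{trans}
Suppose that $Y$ has large monodromy, and let $\mathcal Z\subset\Fl_{\overline\Q_p}$ be closed of codimension at least $\dim Y$. Then the set of $y\in\Omega(K_v)$ with $\mathcal P(y)\in\mathcal Z$ is not Zariski dense in $Y_{K_v}$.
\end{lem}

\begin{prv}
Replacing $\mathcal Z$ by the closure of its $\Q_p$-points, we may assume it is defined over $\Q_p$. The analytic set $\mathcal P^{-1}(\mathcal Z)$ has finitely many irreducible components. Suppose that the $\Q_p$-points of one of them, $B$, are Zariski dense in $Y_{K_v}$. Choose $y\in B(\Q_p)\cap Y^\circ$. Let $\mathcal O$ be the algebraic local ring of $Y_{K_v}$ at $y$, and let $J\subset\widehat{\mathcal O}$ be the ideal of $\mathcal P^{-1}(\mathcal Z)$.

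The affinoid algebra of the reduced space $B$ is a noetherian domain, so it injects into its completion at $y$. A section of a line bundle on $Y_{K_v}$ which vanishes modulo $J$ therefore vanishes on $B$, and so is zero. Thus $\mathcal O\to\widehat{\mathcal O}/J$ is injective. By Krull's theorem, each finite-dimensional subspace of $\mathcal O$ injects into $\widehat{\mathcal O}/(J+\mathfrak m^k)$ for large $k$. So injectivity persists after any extension of the ground field.

Choose an embedding $K_v\subset\C$ extending $K\subset\C$. The Taylor series of $\mathcal P$ at $y$ is determined by the Gauss--Manin connection, so it is also that of the complex period map. By the analytic Nullstellensatz, the complex germ defined by $J$ lies in no algebraic hypersurface. One of its irreducible components is therefore Zariski dense in $Y_\C$. This component has positive dimension, since large monodromy forces $\dim Y>0$. This contradicts \cite{BT}.
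\end{prv}

\subsection{Proof of Theorem \ref{main}}

Fix $\ell$, and let $p$ be as in Lemma \ref{choice}. For each $v\mid p$, the space $Y(K_v)$ is compact. We cover it by finitely many polydiscs as in Proposition \ref{disc}. We will include $Y-Y^\circ$ in each $Z_v$, so we need only consider Selmer points with $x_v\in Y^\circ$ for all $v\mid p$.

For each such $x$, choose a maximal chain $W(x)$ of totally isotropic subrepresentations of $V_{x,p}$. The representations $\gr_iW(x)$ are irreducible for $i\ge1$. The representation $\gr_0W(x)$ has no non-zero totally isotropic subrepresentation. Each of its subrepresentations is thus non-degenerate and has an orthogonal complement, so $\gr_0W(x)$ is semisimple. By Lemma \ref{fin}, applied to the prime $p$, the sequence $(\gr_iW(x))_{i\ge0}$ takes finitely many values up to isomorphism.

The Lie algebra $\fu_{W(x)}$ is a subrepresentation of $\mathfrak{so}(V_{x,p})$. Lemma \ref{bal} provides a place $v\mid p$ at which it satisfies $t\ge0$. Choose such a place, and one of our polydiscs $\Omega$ containing $x_v$. The sequence $(\gr_iW(x))$, the place $v$ and the polydisc $\Omega$ divide the Selmer points into finitely many classes. It suffices to show that, in each class, the points $x_v$ are not Zariski dense in $Y_{K_v}$.

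Fix a class. Apply $\bD$ at $v$, and use Proposition \ref{disc} to identify all the spaces $\bD(V_{x,p})$ with one space $(D,\Phi)$. Each $x$ in the class gives a pair
\[\bigl(\bD(W(x)),\ \mathcal P(x_v)\bigr).\]
These pairs all have the same type, and they satisfy $t(\fu)\ge0$. By Proposition \ref{ochiai} and the choice of $p$, we have $z(\Phi)\le g_0$. Lemmas \ref{flag} and \ref{num} now show that the points $\mathcal P(x_v)$ lie in a closed subset of $\Fl$ of codimension at least $\dim\bP\ge\dim Y$. By Lemma \ref{trans}, the points $x_v$ are not Zariski dense. This constructs the sets $Z_v$.

Finally, $Y(K)$ is the union of the finitely many sets $Y(K)\cap Z_v$. The Zariski closure of a set of rational points commutes with field extension, so none of these sets is dense in $Y$. \hfill$\Box$

\section{Application to the Bombieri--Lang conjecture}

\subsection{The exceptional set}

We keep the hypotheses of Theorem \ref{main} on $n$ and $d$. By \cite[Theorem 1.5 and Corollary 1.6]{BKU1}, the strict special subvarieties of $\bP^\circ$ on which the period map is non-constant are contained in finitely many of them. Let $E$ be the union of these subvarieties and of $\Delta$. It is a proper closed subset of $\bP_\C$.

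Let $Z\subset\bP^\circ$ be an irreducible subvariety, not contained in $E$, on which the period map is non-constant. Then $Z$ lies in no strict special subvariety, so its generic Mumford--Tate group is $SO_N$. Its connected algebraic monodromy group is a non-trivial normal subgroup of this group \cite{And}, hence equals $SO_N$.

\begin{prop}\label{strong}
Let $\Pi$ be as in Proposition \ref{geom}, and let $K$ be a number field over which $\pi:Y_\Pi\to\Pi$ is defined. Then $Y_\Pi(K)-\pi^{-1}(E)$ is finite.
\end{prop}

\begin{prv}
Otherwise the Zariski closure of this set has an irreducible component $Z$ of positive dimension with $\pi(Z)\not\subset E$. It is geometrically irreducible, because its $K$-points are dense. By Proposition \ref{geom}, a resolution $\widetilde Z$ of $Z$ is a complete family with non-constant period map. By the preceding discussion it has large monodromy. Since $\widetilde Z(K)$ is Zariski dense, this contradicts Theorem \ref{main}.
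\end{prv}

A general $\Pi$ is not contained in $E$, so $E_\Pi=\pi^{-1}(E)$ is a proper closed subset of $Y_\Pi$. As we are free to enlarge $K$, Propositions \ref{geom} and \ref{strong} prove Corollary \ref{lang}, apart from its last assertion.

\subsection{The case where $\Pi$ is a plane}

If $\dim\Pi=2$, the components of the Zariski closure of $Y_\Pi(K)$ are points and curves. By Proposition \ref{geom}, every curve on $Y_\Pi$ has geometric genus at least $2$, so it has finitely many $K$-points \cite{Fa1}. Hence $Y_\Pi(K)$ is finite, which completes the proof of Corollary \ref{lang}.

For Corollary \ref{modm}, consider the finite \'etale cover
\[I=\mathrm{Isom}\bigl((\Z/m)^N,\ \V/m\V\bigr)\longrightarrow\Pi-\Delta.\]
Each of its geometric components is isomorphic to $Y_\Pi^\circ$. Enlarge $K$ so that these components and isomorphisms are defined over $K$, so that $K$ contains the $m$-th roots of unity, and so that $G_K$ acts trivially on the given module. The fibre of $\V/m\V$ at $x$ is a submodule of $H^n(X_{x,\overline K},\Z/m)(n/2)$. Every point $x$ as in the corollary therefore lifts to $I(K)$, and this set is finite by Corollary \ref{lang}.

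\end{document}
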